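\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\EE{{\mathbb E}}
\def\scrA{{\mathcal A}}
\def\scrB{{\mathcal B}}
\def\scrF{{\mathcal F}}
\def\scrJ{{\mathcal J}}
\def\scrK{{\mathcal K}}
\def\scrL{{\mathcal L}}
\def\scrN{{\mathcal N}}
\def\scrP{{\mathcal P}}
\def\scrQ{{\mathcal Q}}
\def\scrT{{\mathcal T}}
\def\bT{{\mathbf T}}
\def\bV{{\mathbf V}}
\def\fm{{\mathfrak m}}
\def\eps{\varepsilon}
\def\e{\mathrm{e}}
\def\i{\mathrm{i}}
\def\d{\mathrm{d}}
\def\tot{\mathrm{tot}}
\def\HS{\mathrm{HS}}
\def\hK{\widehat K}
\def\Op{\operatorname{Op}}
\def\Tr{\operatorname{Tr}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\supp{\operatorname{supp}}

\title[The undamped quantum Lorentz gas]{Derivation of the linear Boltzmann equation from the undamped quantum Lorentz gas without long-range order}
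\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the linear Boltzmann equation in the low-density limit of the quantum Lorentz gas with no damping, for scatterers of any strength and in every dimension $d\geq2$. Besides uniform discreteness and a density, we assume only that a typical scatterer cannot be located to within a few wavelengths from the scatterers at distances comparable to the mean free path. On all shorter scales the configuration may be completely rigid. The theorem covers every stationary hard-core point process with trivial tail $\sigma$-algebra, and no rate of mixing is needed. It also covers every deterministic configuration, including lattices and quasicrystals, once it is cut into an arbitrarily slowly growing number of blocks and the blocks are shifted at random by an arbitrarily slowly growing number of wavelengths.
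\end{abstract}

\maketitle

\section{Introduction}

The quantum Lorentz gas describes one particle moving among fixed scatterers centred on a point set $\scrP\subset\RR^d$. In the low-density (Boltzmann--Grad) limit the radius of the scatterers tends to zero, and the motion is observed on the scale of the mean free path. One would like to know for which point sets the limit is governed by the linear Boltzmann equation.

For a classical particle this equation holds for Poisson configurations \cite{Gal,Spohn78,BBS}. Other kinetic equations arise for crystals, quasicrystals and polycrystals with macroscopic grains \cite{CG,MS1,MS2,MS3}. In the quantum case, after the weak-coupling results \cite{Spohn77,EY}, Eng and Erd\H os \cite{EE} and Mikkelsen \cite{Mik} derived the equation in three dimensions for small potentials placed at independent positions. For lattices, Griffin and Marklof \cite{GM1,GM2} obtained a different limit, conditional on a hypothesis of Berry--Tabor type.

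Our starting point is a theorem of Griffin \cite{Gri}, which builds on work of Castella \cite{Cas}. It says that the linear Boltzmann equation holds for a general uniformly discrete configuration if a damping term is added to the von Neumann equation. The damping is removed only after the low-density limit, and it suppresses the interference through which the configuration could make itself felt. Here we keep the unitary dynamics. We show that the only possible obstruction to the linear Boltzmann equation is positional order that persists, at the precision of a wavelength, over a whole mean free path.

The proof does not use the Duhamel expansion of the works above, whose terms cannot be computed for a configuration of unknown local structure. We expand the resolvent in single-site $T$-operators, as in the theory of Foldy and Lax \cite{Fol,Lax}. We group the scatterers into small macroscopic cubes and remove one cube at a time. Removing one summand goes back to Marchenko and Pastur \cite{MP}, and the resulting recursion is analogous to the $T$-equation used for the Anderson model by Black, Drogin and Hern\'andez \cite{BDH}. The difficulty here is that a cube contains many scatterers about whose relative positions nothing is known, so that no averaging is available for a wave which visits the same cube twice. We control such waves by induction: the Boltzmann formula for $n$ collisions shows that a return after $n$ collisions is unlikely, and this gives the formula for $n+1$ collisions.

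Let $d\geq2$. Let $W$ be real, bounded and supported in a ball $\scrB$, and let $\lambda$ be real, smooth and compactly supported in an open cube $\scrQ_0$. Neither needs to be small. As in \cite{Gri} the wavelength is comparable to the scatterer radius $r$. The Hamiltonian and the von Neumann equation are
\begin{equation}
H_r=-\frac{r^2}{2}\Delta+\sum_{q\in\scrP_r}\lambda(r^{d-1}q)\,W\big(r^{-1}(z-q)\big),\qquad
\partial_t\rho_t=-\frac{\i}{r}[H_r,\rho_t].
\end{equation}
For a phase-space density $a$ we use the rescaled Weyl quantisation
\[
\Op_r(a)=(2\pi r^d)^{d/2}\,a^{w}(r^{d-1}z,-\i r\nabla),
\]
normalised so that $\Tr(\Op_r(a)\Op_r(b))=\int ab$.

The set $\scrP_r$ is random, and its law may depend on $r$. We assume that distinct points are at distance at least $c_\scrP>0$, and we make two hypotheses.
\begin{enumerate}
\item[(H1)] \emph{Density one.} For every $g\in C_c(\RR^d)$ we have, in probability,
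\[
r^{d(d-1)}\sum_{q\in\scrP_r}g(r^{d-1}q)\to\int g .
\]
\item[(H2)] \emph{No long-range order.} Let $\scrQ\subset\scrQ_0$ be an open cube and $\scrK\subset\scrQ$ a closed cube. Let $\mu_r$ be the conditional intensity measure of $\scrP_r\cap r^{1-d}\scrK$ given $\scrP_r\cap r^{1-d}(\scrQ_0\setminus\scrQ)$. Then for every $R>0$
\[
r^{d(d-1)}\,\EE\,(\mu_r\otimes\mu_r)\{(q,q'):|q-q'|\leq Rr\}\to0 .
\]
\end{enumerate}
In words, (H2) says that if the configuration in $r^{1-d}\scrQ$ is resampled, then only a vanishing fraction of the scatterers in $r^{1-d}\scrK$ land within $R$ wavelengths of an old one.

Write $H_0=-\frac12\Delta$ and $G_0(\cdot)=(H_0-\cdot)^{-1}$. As an operator on $L^2(\scrB)$, $G_0$ extends norm-continuously from the upper half-plane to $E>0$, and $1+\mu G_0(E+\i0)W$ is invertible for all real $\mu$ and all $E>0$. This is the limiting absorption principle together with the absence of positive eigenvalues \cite{Agm,RS}. With $e_y(z)=\e^{\i y\cdot z}$, define
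\begin{gather}
T_\mu(E)=\mu W\big(1+\mu G_0(E+\i0)W\big)^{-1},\\
\Sigma_\mu(y,y')=(2\pi)^{1-d}\,\big|\langle e_y,T_\mu(\tfrac12|y|^2)e_{y'}\rangle\big|^2\,\delta(\tfrac12|y|^2-\tfrac12|y'|^2).
\end{gather}
The optical theorem reads
\begin{equation}\label{optical}
\Sigma^\tot_\mu(y):=\int\Sigma_\mu(y',y)\,\d y'=\int\Sigma_\mu(y,y')\,\d y'=-2\Im\langle e_y,T_\mu(\tfrac12|y|^2)e_y\rangle .
\end{equation}
Hence the linear Boltzmann equation
\begin{equation}\label{LBE}
(\partial_t+y\cdot\nabla_x)f(t,x,y)=\int\Sigma_{\lambda(x)}(y,y')f(t,x,y')\,\d y'-\Sigma^\tot_{\lambda(x)}(y)f(t,x,y)
\end{equation}
defines a positive, mass-preserving contraction semigroup on $L^1$ and on $L^2$.

\begin{thm}\label{main}
Assume {\rm(H1)} and {\rm(H2)}. Let $a,b\in L^2(\RR^{2d})$, let $\rho_0=\Op_r(a)$, and let $f$ solve \eqref{LBE} with $f(0)=a$. Then for every $t_0>0$
\[
\sup_{0\leq t\leq t_0}\Big|\Tr\big(\rho_{r^{1-d}t}\Op_r(b)\big)-\int f(t,x,y)\,b(x,y)\,\d x\,\d y\Big|\to0
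\]
in probability as $r\to0$.
\end{thm}

For a fixed stationary process, (H2) follows from a purely qualitative property. Let $\scrT$ be the tail $\sigma$-algebra, formed by the events that do not depend on the configuration in any bounded set.

\begin{thm}\label{stationary}
Let $\scrP$ be a stationary ergodic point process of intensity one with a hard core. Suppose that its conditional intensity measure given $\scrT$ almost surely has no atoms, as is the case whenever $\scrT$ is trivial. Then the conclusion of Theorem \ref{main} holds for $\scrP_r=\scrP$.
\end{thm}

Examples are the Mat\'ern processes of types I and II, ergodic hard-sphere Gibbs states (fluid or not), and a randomly translated lattice with small i.i.d.\ displacements of any atomless law. The next result shows how little randomness is required.

\begin{thm}\label{mosaic}
Let $\scrP$ be any deterministic uniformly discrete set satisfying {\rm(H1)}. For each $r$, partition $\scrP$ into blocks whose diameters are uniformly $o(r^{1-d})$. Form $\scrP_r$ by translating each block rigidly, by independent vectors uniformly distributed in the ball $|z|\leq\eta_r$. Suppose that $\eta_r\leq c_\scrP/3$ and $\eta_r/r\to\infty$. Then the conclusion of Theorem \ref{main} holds.
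\end{thm}

These are the deterministic configurations of \cite{Gri}, with the damping replaced by a static perturbation which can be arbitrarily small. Both $\eta_r/r$ and the number of blocks that the particle can meet may grow as slowly as we wish. Each block can be a perfect crystal or quasicrystal almost a mean free path across.

In view of \cite{GM2}, some hypothesis such as (H2) should be necessary. We do not determine the limit for an unperturbed lattice or quasicrystal, where (H2) fails. Also, like \cite{Gri}, we treat Hilbert--Schmidt data and uniformly discrete sets, so our theorem does not contain the pure-state results of \cite{EE,Mik}.

In Section \ref{sec:exp} we state a lower bound for the resolvent and expand the resolvent in $T$-operators. In Section \ref{sec:reg} we cut off short flights and introduce the cubes. Section \ref{sec:lim} is the heart of the paper and computes the limit of every term. In Section \ref{sec:LBE} we sum the series and prove the three theorems.

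\section{Deriving a Multiple Scattering Expansion}\label{sec:exp}

Put $\eps=r^d$ and measure lengths in units of $r$. The Hamiltonian becomes
\[
H=H_0+\sum_j\lambda(\eps z_j)W(z-z_j),
\]
where $z_j$ runs over the points of $r^{-1}\scrP_r\cap\eps^{-1}\scrQ_0$, and the propagator is $\e^{-\i tH/\eps}$. We write $\Op(a)=a^w(\eps z,-\i\nabla)$.

The $z_j$ are $c_\scrP\eps^{-1/d}$-separated. A ball of radius $R$ therefore holds at most $C(1+\eps R^d)$ of them, and there are $O(\eps^{1-d})$ in all. For bounded piecewise continuous $g\geq0$, comparison with an integral gives
\begin{equation}\label{count}
\limsup_{\eps\to0}\,\sup_j\sum_{j'\neq j}|z_j-z_{j'}|^{1-d}g(\eps|z_j-z_{j'}|)\leq C\int_0^\infty g .
\end{equation}

Fix real $\alpha,\beta\in C_c^\infty(\RR^d\times(\RR^d\setminus\{0\}))$ and a compact interval $I\subset(0,\infty)$ containing the energies $\frac12|y|^2$ on $\supp\alpha$. Choose $\chi\in C_c^\infty(\RR^d\setminus\{0\})$ with values in $[0,1]$, equal to one near the shells $\frac12|y|^2\in I$ and near the momentum supports of $\alpha$ and $\beta$. We also write $\chi$ for $\chi(-\i\nabla)$. For $s>0$ and real $E$ put
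\begin{gather*}
F=\chi\Op(\alpha),\qquad F'=\chi\Op(\beta),\qquad \tau=(2\pi\eps)^{d-1}\Tr,\\
G=(H-E-\tfrac{\i}{2}\eps s)^{-1},\qquad G_0=G_0(E+\tfrac{\i}{2}\eps s),\qquad Y=\eps F'^*GF .
\end{gather*}
By Plancherel's theorem,
\begin{equation}\label{planch}
\int_0^\infty\e^{-st}(2\pi\eps)^d\,\|F'^*\e^{-\i tH/\eps}F\|_\HS^2\,\d t=\int_\RR\tau(|Y|^2)\,\d E .
\end{equation}

The classical counterpart is an integral over broken rays with vertices $x_{i+1}=x_i+\sigma_iy_i$. On such rays define the measure
\[
\d\fm_n=\delta(\tfrac12|y_0|^2-E)\,\d x_0\,\d y_0\prod_{i=1}^n\Sigma_{\lambda(x_i)}(y_i,y_{i-1})\,\d y_i\prod_{i=0}^n\d\sigma_i ,
\]
and set
\begin{multline}\label{J}
\scrJ(E)=\sum_{n\geq0}\int_{\sigma_i>0}\alpha(x_0,y_0)^2\beta(x_{n+1},y_n)^2\\
\times\prod_{i=0}^n\exp\Big(-s\sigma_i-\int_0^{\sigma_i}\Sigma^\tot_{\lambda(x_i+\sigma y_i)}(y_i)\,\d\sigma\Big)\,\d\fm_n .
\end{multline}
By the collision series for \eqref{LBE}, $\int_I\scrJ\,\d E$ is the Laplace transform of $\int f(t)\beta^2$ when $f(0)=\alpha^2$.

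From now on $E$ is uniformly distributed in $I$ and independent of $\scrP_r$, and $\EE$ includes the average over $E$. We write $v=\sqrt{2E}$. For $0<p<\infty$ put $\|A\|_p=(\EE\,\tau|A|^p)^{1/p}$, and let $\|A\|$ be the operator norm. H\"older's inequality holds for all these exponents \cite{FK}. Since mass is conserved, it will be enough to prove a lower bound.

\begin{prop}[Lower bound]\label{lower}
There is $s_0$, depending only on $I$, $W$ and $\lambda$, such that for $s\geq s_0$
\[
\lim_{\eps\to0}\EE\big(\scrJ(E)-\tau(|Y|^2)\big)_+=0 .
\]
\end{prop}

Let $J_z:L^2(\scrB)\to L^2(\RR^d)$ be translation by $z$ and extension by zero. Let $J$ be the row operator $(J_{z_j})_j$ on $\bigoplus_jL^2(\scrB)$, which is an isometry for small $\eps$. Then $H=H_0+J\bV J^*$ with $\bV=\bigoplus_j\lambda(\eps z_j)W$. Split $J^*G_0J=\Gamma_0+\Gamma$ into its diagonal and off-diagonal blocks, and put
\[
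\bT_\eps=\bV(1+\Gamma_0\bV)^{-1},\qquad T(x)=T_{\lambda(x)}(E),\qquad \bT=\textstyle\bigoplus_jT(\eps z_j).
\]
The function $T$ is smooth and supported in $\supp\lambda$, and $\|\bT_\eps-\bT\|\to0$ uniformly. Finally let
\[
u=\eps^{1/2}J^*G_0F,\qquad u'=\eps^{1/2}F'^*G_0J,\qquad u''=\eps^{1/2}F'^*GJ .
\]

\begin{lem}\label{expansion}
For every $m\geq1$,
\begin{equation}\label{foldy}
Y=\eps F'^*G_0F-\sum_{n=0}^{m-1}u'\bT_\eps(-\Gamma\bT_\eps)^nu-u''\bV(-\Gamma\bT_\eps)^mu .
\end{equation}
Moreover $\|Y\|_2$ and $\|u''\|_2$ are bounded as $\eps\to0$.
\end{lem}

\begin{proof}
Let $u_n=(-\Gamma\bT_\eps)^nJ^*G_0F$ and $\Psi=G_0F-G_0J\bT_\eps\sum_{n<m}u_n$. Using $\bT_\eps=\bV(1-\Gamma_0\bT_\eps)$ we find
\[
(H-E-\tfrac\i2\eps s)\Psi=F+J\bV u_m .
\]
Applying $\eps F'^*G$ gives \eqref{foldy}. The bound on $Y$ follows from \eqref{planch}.

Let $\Pi$ be the spectral projection of $H$ onto $(-\infty,1+\max I]$. The potential is uniformly bounded, so the Feynman--Kac formula gives
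\[
\Tr(J^*\Pi J)\leq C\Tr(J^*\e^{-H}J)\leq C\eps^{1-d}.
\]
As $\int G^*G\,\d E=2\pi/(\eps s)$, it follows that $\eps^{1/2}F'^*G\Pi J$ is bounded in $\|\cdot\|_2$. The same holds with $1-\Pi$ in place of $\Pi$, because $\|G(1-\Pi)\|\leq1$ and $\|F'\|_\HS^2\leq C\eps^{-d}$.
\end{proof}

\section{Regularising the Expansion}\label{sec:reg}

\subsection{Flights}
Let $U(\sigma)=\e^{-\i\sigma(H_0-E)/\eps}$ and $\Phi_\sigma(x,y)=(x+\sigma y,y)$, so that $U(-\sigma)\Op(a)U(\sigma)=\Op(a\circ\Phi_\sigma)$. A \emph{flight} is an operator
\[
D=\int U(\sigma)\Op(b_\sigma)\,\d\sigma .
\]
Here $b_\sigma(x,y)$ is smooth in all its variables and compactly supported in $\sigma$, and all its derivatives are bounded in $x$ and rapidly decreasing in $y$. It may depend continuously on $E$. It may also contain an error which is $O(\eps)$ in this class, and by \emph{the symbol} of $D$ we mean the leading term. We call $D$ \emph{localised} if it decreases rapidly in $x$ as well.

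By the semiclassical calculus \cite[Chapter 4]{Zwo}, flights are bounded uniformly in $\eps$. They form a $*$-algebra, in which $DD'$ and $D^*$ have the symbols
\begin{equation}\label{calculus}
\int(b_{\sigma-\sigma'}\circ\Phi_{\sigma'})\,b'_{\sigma'}\,\d\sigma'\qquad\text{and}\qquad\overline{b_{-\sigma}}\circ\Phi_\sigma .
\end{equation}
If $a$ has bounded derivatives, then $\Op(a)D$ and $D\Op(a)$ are flights with symbols $(a\circ\Phi_\sigma)b_\sigma$ and $b_\sigma a$.

\begin{lem}\label{kernel}
Let $D$ be a flight with symbol $b$. Put $\zeta=z-z'$ and $x=\eps z'$. For bounded $\zeta$ the kernel of $D$ satisfies
\begin{equation}\label{near}
\eps^{-1}D(z,z')=(2\pi)^{1-d}\int\e^{\i y\cdot\zeta}\,b_0(x,y)\,\delta(\tfrac12|y|^2-E)\,\d y+O(\eps).
\end{equation}
For $1\leq|\zeta|\leq C/\eps$,
\begin{equation}\label{far}
\eps^{-1}D(z,z')=\sum_\pm c_\pm\frac{\e^{\pm\i v|\zeta|}}{|\zeta|^{(d-1)/2}}\,b_{\pm\eps|\zeta|/v}\Big(x,\pm v\frac{\zeta}{|\zeta|}\Big)+O\big(|\zeta|^{-(d+1)/2}\big),
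\end{equation}
where $c_\pm=(2\pi)^{(1-d)/2}v^{(d-3)/2}\e^{\mp\i\pi(d-1)/4}$.
\end{lem}

\begin{proof}
Passing to the right quantisation changes the symbol by $O(\eps)$. The kernel is then
\[
(2\pi)^{-d}\int\e^{\i y\cdot\zeta}\,\widehat b\big(\eps^{-1}(\tfrac12|y|^2-E),x,y\big)\,\d y ,
\]
where $\widehat b$, the Fourier transform in $\sigma$, is a Schwartz function of its first argument. Use polar coordinates with $\frac12|y|^2=E+\eps\omega$. Integration over $\omega$ gives \eqref{near}. For \eqref{far}, apply stationary phase on the sphere, write $|y||\zeta|=v|\zeta|+\eps\omega|\zeta|/v+O(\eps\omega^2)$, and use Fourier inversion in $\omega$.
\end{proof}

For localised flights the error in \eqref{near} decreases rapidly in $x$. Such flights are therefore bounded in $\|\cdot\|_p$ for $p\geq2$, and
\begin{equation}\label{trace}
\tau(D^*D')\to\int\overline{b}\,b'\,\d\fm_0 .
\end{equation}

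\subsection{Removing short flights}
We have $\eps G_0=\i\int_0^\infty\e^{-s\sigma/2}U(\sigma)\,\d\sigma$. For $\delta>0$ choose an even $\vartheta\geq0$ in $C_c^\infty(-\delta,\delta)$ with integral one. Choose $\kappa\in C_c^\infty(3\delta,\infty)$ with $0\leq\kappa\leq\e^{-s(\sigma+2\delta)/2}$, in such a way that $\kappa\to\e^{-s\sigma/2}$ locally uniformly on $(0,\infty)$ as $\delta\to0$. Put
\[
\Lambda=\chi\int\vartheta(\sigma)U(\sigma)\,\d\sigma,\qquad
\varphi=\i\chi\int\kappa(\sigma)U(\sigma)\,\d\sigma,\qquad K=\eps^{-1/2}\Lambda J .
\]
On the energy shell $\Lambda\varphi\Lambda$ has the symbol $\i\kappa_\delta$, where $\kappa_\delta=\vartheta*\kappa*\vartheta$. This function vanishes for $\sigma\leq\delta$, is at most $\e^{-s\sigma/2}$, and tends to $\e^{-s\sigma/2}$ for $\sigma>0$.

\begin{lem}\label{cutoff}
The operators $\Gamma$, $u$ and $u'$ are bounded in $\|\cdot\|_2$. The differences
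\[
\Gamma-K^*\varphi K,\quad u-K^*\varphi\Lambda F,\quad u'-F'^*\Lambda\varphi K,\quad F'^*(\eps G_0-\Lambda\varphi\Lambda)F
\]
tend to zero in $\|\cdot\|_2$ when first $\eps\to0$ and then $\delta\to0$.
\end{lem}

\begin{proof}
Let $\Delta_\delta=\int_0^\infty|\kappa_\delta-\e^{-s\sigma/2}|^2\,\d\sigma$, which tends to zero. By the asymptotics of Hankel functions, the kernel of $G_0$ is given by the right-hand side of \eqref{far} with $b_\sigma=\i\e^{-s\sigma/2}1_{\sigma>0}$. The diagonal blocks of $K^*\varphi K$ are $O(\eps)$ in Hilbert--Schmidt norm, by \eqref{near}. Hence \eqref{count} shows that $\|\Gamma\|_2\leq C$ and $\limsup\|\Gamma-K^*\varphi K\|_2^2\leq C\Delta_\delta$.

For any Fourier multiplier $h$, both $\|\eps^{-1/2}J^*h\|_2^2$ and $\|h\Op(\alpha)\|_2^2$ are at most $C\eps^{-1}\EE\int|h(y)|^2\,\d y$. This quantity is bounded for $h=\eps G_0\chi$. By Plancherel's theorem it is at most $C\Delta_\delta+O(\eps)$ for $h=(\eps G_0-\Lambda\varphi\Lambda)\chi$. This proves the other statements.
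\end{proof}

\subsection{Grouping the scatterers}
Divide $\scrQ_0$ into open cubes $\scrQ_\nu$ of side $\ell$, and let $\scrK_\nu$ be the concentric closed cube of side $\ell(1-\ell)$. Let $K_\nu$ be the restriction of $K$ to the scatterers with $\eps z_j\in\scrK_\nu$. Let $\scrF_\nu$ be the $\sigma$-algebra generated by $E$ and by the scatterers with $\eps z_j\notin\scrQ_\nu$.

We fix some conventions. The notation $o(1)$ refers to the limit $\eps\to0$ followed by $\ell\to0$, and $o_\eps(1)$ to the limit $\eps\to0$ at fixed $\ell$. Inequalities are claimed for $\eps$ small in terms of $\ell$. Until the end of Section \ref{sec:lim}, constants may depend on $\delta$ and on the flights involved, but not on $\eps$ or $\ell$. We shall compare two cut-offs, so $\Lambda',K',\dots$ denote the objects built from a second value $\delta'$, which may equal $\delta$.

Let $D$ be a flight or the identity, and let $b$ be the symbol of $\Lambda D\Lambda'$. Define an operator on $L^2(\scrB)$ by
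\begin{equation}\label{block}
A_D(x)=(2\pi)^{1-d}\int b_0(x,y)\,|e_y\rangle\langle e_y|\,\delta(\tfrac12|y|^2-E)\,\d y .
\end{equation}
Lemma \ref{kernel} and \eqref{count} give
\begin{equation}\label{diag}
\sum_\nu\Big\|K_\nu^*DK_\nu'-\bigoplus_{\eps z_j\in\scrK_\nu}A_D(\eps z_j)\Big\|_2^2\leq C\ell .
\end{equation}
They also give $\tau(K_\nu^*K_\nu)\leq C\ell^d$ and $\|K-\sum_\nu K_\nu\|_2^2\leq C\ell$.

Take $D=1$, $\Lambda'=\Lambda$ and $C_0=2\sup\|A_1\|$, and truncate:
\[
\hK_\nu=K_\nu\,1_{[0,C_0]}(K_\nu^*K_\nu),\qquad \hK=\sum_\nu\hK_\nu .
\]
By Weyl's inequality, an eigenvalue of $K_\nu^*K_\nu$ above $C_0$ is at most twice the corresponding eigenvalue of the difference in \eqref{diag}. Therefore
\begin{equation}\label{trunc}
\|\hK_\nu\|^2\leq C_0,\qquad \sum_\nu\|K_\nu-\hK_\nu\|_p^p\leq C\ell\quad(p=2,4),\qquad \|K-\hK\|_2=o(1).
\end{equation}
By H\"older's inequality, \eqref{diag} remains true with $\hK_\nu,\hK'_\nu$ in place of $K_\nu,K'_\nu$ and with $o(1)$ on the right.

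For an operator-valued function $A$ put $\widetilde A(x,y)=\langle e_y,A(x)e_y\rangle$. We define
\begin{equation}\label{letters}
Z_\nu=\hK_\nu\bT\hK_\nu^*,\qquad Z=\sum_\nu Z_\nu=\hK\bT\hK^*,\qquad S=\Lambda\Op(\widetilde T)\Lambda,\qquad X=Z-S .
\end{equation}
The localised flight $S$ describes coherent forward scattering, and $X$ is the fluctuation around it. Note that $Z_\nu$ depends only on $E$ and on the scatterers in $\scrK_\nu$.

\section{Computing the Limit $r\to0$}\label{sec:lim}

A flight is \emph{retarded} if it is supported in $\sigma\geq3\delta$. A \emph{chain} of length $n$ is a product
\begin{equation}\label{chain}
w=D_nXD_{n-1}\cdots XD_0
\end{equation}
of flights and factors $X$, in which $D_0$ is localised and $D_1,\dots,D_{n-1}$ are retarded. Its symbols $b^0,\dots,b^n$ are those of $\Lambda D_0,\Lambda D_1\Lambda,\dots,\Lambda D_{n-1}\Lambda,D_n\Lambda$. For $n=0$ we take the symbol of $D_0$.

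\begin{prop}[Limit of chains]\label{ladder}
Let $w$ and $w'$ be chains of lengths $n$ and $n'$, built with $\delta$ and $\delta'$. Then
\[
\EE\,\Big|\tau(w^*w')-1_{n=n'}\int\prod_{i=0}^n\overline{b^i_{\sigma_i}(x_i,y_i)}\,b'^{\,i}_{\sigma_i}(x_i,y_i)\,\d\fm_n\Big|=o(1).
\]
\end{prop}

\subsection{Averaging over one cube}
Let $A(x)$ be a bounded continuous function with values in the bounded operators on $L^2(\scrB)$, depending continuously on $E$. We use the same letter for $\bigoplus_jA(\eps z_j)$. Put
\[
M_\nu^A=\Lambda\Big(\int_{\scrK_\nu/\eps}J_zA(\eps z)J_z^*\,\d z\Big)\Lambda' ,
\]
and write $M_\nu$ for the case $A=1$, $\Lambda'=\Lambda$. The next lemma is the only place where (H1) and (H2) are used.

\begin{lem}\label{mean}
We have $\|\EE[K_\nu AK_\nu'^*\mid\scrF_\nu]-M_\nu^A\|_2=o_\eps(1)$ and $\|M_\nu^A\|\leq C\ell$. If $A$ is smooth and compactly supported in $\scrQ_0$, then
\[
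\Big\|\sum_\nu M_\nu^A-\Lambda\Op(\widetilde A)\Lambda'\Big\|_2=o(1).
\]
\end{lem}

\begin{proof}
Let $N_z=\eps^{-1}\Lambda J_zA(\eps z)J_z^*\Lambda'$. The first difference equals $\int N_z\,\d\omega(z)$ with $\omega=\mu-\eps\,\d z$ on $\scrK_\nu/\eps$, where $\mu$ is the conditional intensity in the present units. Its squared norm is
\begin{equation}\label{double}
(2\pi\eps)^{d-1}\,\EE\iint\Tr(N_z^*N_{z'})\,\d\omega(z)\,\d\omega(z').
\end{equation}
The trace is that of a product of $A(\eps z)^*$, $\eps^{-1}J_z^*\Lambda^2J_{z'}$, $A(\eps z')$ and $\eps^{-1}J_{z'}^*\Lambda'^2J_z$. By Lemma \ref{kernel} it is $O((1+|\zeta|)^{1-d})$, where $\zeta=z-z'$.

The region $|\zeta|\leq R$ contributes $o_\eps(1)$ to \eqref{double}, by (H2). The region $R<|\zeta|\leq2\eta/\eps$ contributes $O(R^{1-d}+\eta)$, because a ball of radius $\rho$ has $\mu$-mass $O(1+\eps\rho^d)$. For $|\zeta|\geq\eta/\eps$, formula \eqref{far} shows that the trace equals
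\[
\eps^{d-1}\big(h_0+h_+\e^{2\i v|\zeta|}+h_-\e^{-2\i v|\zeta|}+o_\eps(1)\big),
\]
where $h_0$ and $h_\pm$ are continuous functions of $(E,\eps z,\eps z')$. We separate this region from the others by a continuous cut-off. The measure $\omega$ does not depend on $E$, so the oscillating terms vanish on averaging over $E$, by the Riemann--Lebesgue lemma. The term $h_0$ vanishes by (H1): the image of $\eps^{d-1}\omega$ under $z\mapsto\eps z$ has bounded total variation and tends weakly to zero in probability. Now let $R\to\infty$ and $\eta\to0$.

Next let $\psi$ be a smooth cut-off, equal to one near $\scrK_\nu$ and supported in a cube of side $2\ell$. Then $\|M_\nu^A\|\leq C\|\psi(\eps z)\Lambda\|\,\|\psi(\eps z)\Lambda'\|$. Since $\chi$ vanishes near $y=0$, we have $\|\psi\chi^2U(\sigma)\psi\|=o_\eps(1)$ for $|\sigma|\geq C\ell$. Hence $\|\psi\Lambda\|^2=\|\psi\Lambda^2\psi\|\leq C\ell$.

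Finally, $\int_{\RR^d}J_zA(\eps z)J_z^*\,\d z$ is a pseudodifferential operator with amplitude $\langle e_y,A(x)e_{y'}\rangle$, and so it has principal symbol $\widetilde A$. The part of $\scrQ_0$ outside the $\scrK_\nu$ has volume $O(\ell)$. Its contribution has squared norm at most $C\iint|x-x'|^{1-d}\,\d x\,\d x'$, integrated over that part, and this tends to zero.
\end{proof}

Since $\int J_zJ_z^*\,\d z$ is a multiplication operator, we also have
\begin{equation}\label{dominate}
0\leq\sum_{\nu\in\scrN}M_\nu\leq|\scrB|\,\Lambda\,\psi(\eps z)^2\Lambda
\end{equation}
for any set $\scrN$ of cubes and any smooth $\psi$ equal to one near these cubes.

\begin{lem}\label{moments}
For $2\leq p<\infty$ we have $\|X\|_p\leq C_p$.
\end{lem}

\begin{proof}
It is enough to bound $\hK\hK^*=\sum_\nu Q_\nu$, where $Q_\nu=\hK_\nu\hK_\nu^*$. Order the cubes, and let $\EE_{\nu-1}$ denote conditioning on $E$ and on the cubes before $\nu$. Put $Q=\sum_\nu\EE_{\nu-1}Q_\nu$.

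By Lemma \ref{mean} and \eqref{dominate}, $Q$ is at most $|\scrB|$ plus an operator which is $o_\eps(1)$ in $\|\cdot\|_2$. Thus $\|(Q-|\scrB|)_+\|_2=o_\eps(1)$. Also $\|Q\|\leq C\ell^{-d}$ and $\|Q\|_1\leq C$. It follows that $\|Q\|_q\leq C_q$ for all $1\leq q<\infty$.

The noncommutative Burkholder inequality of Junge and Xu \cite{JX} states that, for self-adjoint martingale differences $d_\nu$ and $2\leq p<\infty$,
\[
\Big\|\sum_\nu d_\nu\Big\|_p\leq C_p\Big(\sum_\nu\|d_\nu\|_p^p\Big)^{1/p}+C_p\Big\|\sum_\nu\EE_{\nu-1}d_\nu^2\Big\|_{p/2}^{1/2}.
\]
For $d_\nu=Q_\nu-\EE_{\nu-1}Q_\nu$ we have $\|d_\nu\|_p^p\leq C\ell^d$ and $\sum_\nu\EE_{\nu-1}d_\nu^2\leq C_0Q$. The lemma follows.
\end{proof}

A \emph{word} is a product of flights and of factors $X$, $X'$ and their adjoints, which does not consist solely of non-localised flights. For a word $P$, let $P^{(\nu)}$ be the result of removing the cube $\nu$, that is, of replacing each $X$ by $X-Z_\nu$ and each $X'$ by $X'-Z'_\nu$. It is $\scrF_\nu$-measurable.

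By Lemma \ref{moments}, $P$ and $P^{(\nu)}$ are bounded in $\|\cdot\|_p$ for $2\leq p<\infty$. We also have $\|Z_\nu\|_q\leq C\ell^{d/q}$ for $q\geq1$, so H\"older's inequality gives
\begin{equation}\label{remove}
\|P-P^{(\nu)}\|_1\leq C\ell^{d-1/2}.
\end{equation}
Call a random variable $\xi$ \emph{stable} if $|\xi|\leq1$ and there are $\scrF_\nu$-measurable $\xi_\nu$ with $|\xi_\nu|\leq1$ and $\max_\nu\EE|\xi-\xi_\nu|^2=o(1)$.

\begin{lem}\label{replace}
Let $P$ be a word.
\begin{enumerate}
\item[(a)] For any set $\scrN$ of cubes,
\[
\sum_{\nu\in\scrN}\EE\,\tau(K_\nu K_\nu^*P^{(\nu)})=\sum_{\nu\in\scrN}\EE\,\tau(M_\nu P)+o(1).
\]
\item[(b)] $\sum_\nu\|P^{(\nu)}K_\nu\|_2^2\leq C$, and $\sum_\nu\|P^{(\nu)}\hK_\nu\|_p^p\leq C_p$ for $2\leq p<\infty$.
\item[(c)] If $\xi$ is stable, then
\[
\sum_\nu\EE\,\xi\,\tau(\hK_\nu A\hK_\nu'^*P^{(\nu)})=\sum_\nu\EE\,\xi\,\tau(M_\nu^AP)+o(1).
\]
\end{enumerate}
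\end{lem}

\begin{proof}
(a) Condition on $\scrF_\nu$. By Lemma \ref{mean} we may replace $K_\nu K_\nu^*$ by $M_\nu$, with error $o_\eps(1)$. We then replace $P^{(\nu)}$ by $P$. By \eqref{remove} the total error is $O(\ell^{-d}\cdot\ell\cdot\ell^{d-1/2})=O(\ell^{1/2})$.

(b) Apply (a) and \eqref{dominate} to the word $|P|^p$, with $p$ even. This gives $\sum_\nu\EE\,\tau(K_\nu^*|P^{(\nu)}|^pK_\nu)\leq C_p$, which for $p=2$ is the first bound. As $\|\hK_\nu\|^2\leq C_0$, Jensen's trace inequality gives
\[
\tau\big(|P^{(\nu)}\hK_\nu|^p\big)\leq C_p\,\tau\big(\hK_\nu^*|P^{(\nu)}|^p\hK_\nu\big)\leq C_p\,\tau\big(K_\nu^*|P^{(\nu)}|^pK_\nu\big).
\]
Other values of $p$ follow by interpolation.

(c) By \eqref{trunc}, part (b) and the Cauchy--Schwarz inequality, we may remove the hats. The same inequality gives
\[
\big|\tau\big((K_\nu AK_\nu'^*-M_\nu^A)P^{(\nu)}\big)\big|\leq C\ell^{d/2}\,\tau\big((K_\nu K_\nu^*+M_\nu)|P^{(\nu)}|^2\big)^{1/2}.
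\]
By the proof of (a) and (b), the expectations of the squares of the right-hand sides sum to $O(\ell^d)$. There are $O(\ell^{-d})$ cubes, so in the expression on the left we may exchange the weight $\xi$ for $\xi_\nu$ at a total cost $o(1)$. We then conclude as in (a).
\end{proof}

\subsection{Recollision terms}
The next lemma says that a wave which leaves a cube does not come back to it.

\begin{lem}\label{return}
Let $P$ have the form \eqref{chain}, except that $D_0$ need not be localised. Suppose that either
\begin{enumerate}
\item[(i)] $n=0$, $D_0$ is retarded and $\delta'=\delta$; or
\item[(ii)] $n\geq1$, and Proposition \ref{ladder} holds for pairs of chains of length $n$.
\end{enumerate}
Then $\sum_\nu\|\hK_\nu'^*P^{(\nu)}\hK_\nu\|_2^2=o(1)$.
\end{lem}

\begin{proof}
In case (i) the symbol of $\Lambda D_0\Lambda$ vanishes at $\sigma=0$, and the claim follows from \eqref{diag}.

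In case (ii), fix $\eta>0$ and divide $\scrQ_0$ into cubes of side $\eta$, indexed by $\gamma$. Let $\scrN_\gamma$ be the set of those $\nu$ for which $\scrQ_\nu$ has its centre in the cube $\gamma$, with ties broken arbitrarily. Choose a smooth cut-off $\psi_\gamma$, equal to one on the concentric cube of side $2\eta$ and supported in that of side $3\eta$. Choose a smooth $h_\gamma(x,y)\in[0,1]$ which equals one near the set
\[
\{(x,y):y\in\supp\chi,\ x+\sigma y\in\supp\psi_\gamma\text{ for some }|\sigma|\leq\delta'\}
\]
and is supported within distance $\eta$ of this set.

Symbols with disjoint supports compose to $O(\eps^\infty)$, so $\psi_\gamma(\eps z)\Lambda'(1-\Op(h_\gamma))=O(\eps^\infty)$. For $\nu\in\scrN_\gamma$ and small $\ell$ this gives
\[
\hK_\nu'^*=\hK_\nu'^*\Op(h_\gamma)+O(\eps^\infty).
\]
Using \eqref{trunc}, then Lemma \ref{replace}(a) and \eqref{dominate}, we obtain
\begin{align*}
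\sum_{\nu\in\scrN_\gamma}\|\hK_\nu'^*P^{(\nu)}\hK_\nu\|_2^2
&\leq C\sum_{\nu\in\scrN_\gamma}\|\Op(h_\gamma)P^{(\nu)}K_\nu\|_2^2+o(1)\\
&\leq C\,\|\Op(h_\gamma)P\Lambda\psi_\gamma(\eps z)\|_2^2+o(1),
\end{align*}
with $C$ independent of $\eta$.

The last operator is a chain of length $n$. By assumption its squared norm converges to an integral against $\fm_n$. The integrand is at most $C\psi_\gamma(x_0)^2h_\gamma(x_{n+1},y_n)^2$, and the $\sigma_i$ range over a fixed bounded set. Sum over $\gamma$. The result is at most a constant times the $\fm_n$-measure, averaged over $E$, of those rays in a fixed compact set for which $x_0$ lies within $C\eta$ of the line $x_n+\RR y_n$.

As $\eta\to0$ this tends to the measure of $\{x_0\in x_n+\RR y_n\}$. Since $n\geq1$, we have $x_n\neq x_0$ almost everywhere, and given the earlier variables $y_n$ has a density on a sphere of dimension $d-1\geq1$. The limit is therefore zero.
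\end{proof}

\subsection{Ladder terms}

\begin{proof}[Proof of Proposition \ref{ladder}]
We use induction on $\max(n,n')$. The case $n=n'=0$ is \eqref{trace}. By symmetry we may assume that $n'\geq\max(n,1)$.

Let $\Theta$ be the difference in the statement. By \eqref{remove}, the variable $\xi=\overline\Theta/(1+|\Theta|)$ is stable. It suffices to prove that $\EE\,\xi\Theta=o(1)$, since this implies $\EE|\Theta|=o(1)$.

Write $w'=D'_{n'}X'w'_-$ and $P=w'_-w^*D'_{n'}$. Then
\[
\tau(w^*w')=\sum_\nu\tau(Z'_\nu P)-\tau(S'P).
\]
We call the displayed factor $Z'_\nu$ \emph{distinguished}. In the term with index $\nu$, substitute $X=(X-Z_\nu)+Z_\nu$ for every factor $X$ in $P$, do the same for $X'$, and multiply out. We refer to a chosen factor $Z_\nu$ or $Z'_\nu$ as an \emph{insertion}.

\emph{No insertion.} These terms give $\sum_\nu\tau(\hK'_\nu\bT\hK_\nu'^*P^{(\nu)})$. By Lemmas \ref{replace}(c) and \ref{mean} they cancel $\tau(S'P)$, up to $o(1)$, after multiplication by $\xi$ and averaging.

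\emph{Negligible insertions.} Consider a term with $p-1\geq1$ insertions. It is the trace of a cyclic product of $p$ \emph{gaps}, separated by factors $\bT$ or $\bT^*$. Each gap has the form $\hK_\nu^*P_i^{(\nu)}\hK_\nu$, possibly with primes, where $P_i$ is a word or a flight.

For each gap and each $2\leq q<\infty$, the $q$th powers of its $q$-norms have a bounded sum over $\nu$. This follows from Lemma \ref{replace}(b), or directly from \eqref{trunc} if $P_i$ is a flight. Suppose that Lemma \ref{return} applies to one gap or to its adjoint. By interpolation the sum for that gap is then $o(1)$ when $q=p$. By H\"older's inequality, the absolute values of the traces have expected sum $o(1)$.

There is such a gap in each of the following cases.
\begin{itemize}
\item There is an insertion in $w'_-$. Take the gap between the distinguished factor and the nearest such insertion.
\item There are at least two insertions in $w$. Take the gap between two consecutive ones.
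\item There is exactly one insertion, it lies in $w$, and it is not at the leftmost factor $X$ of \eqref{chain}. Take the gap between it and the distinguished factor that contains $D_n^*D'_{n'}$. This gap contains at least one factor $X$.
\end{itemize}
In each case the gap contains fewer than $n'$ factors $X$ or $X'$. If it contains none, it consists of a retarded flight. So the induction hypothesis justifies the use of Lemma \ref{return}.

\emph{The ladder insertion.} If $n=0$ no term remains and we are done. Otherwise write $w=D_nXw_-$ and $D=D_n^*D'_{n'}$. The one remaining term is
\[
\sum_\nu\tau\Big(\hK_\nu\bT^*(\hK_\nu^*D\hK'_\nu)\bT\hK_\nu'^*\,(w'_-w_-^*)^{(\nu)}\Big).
\]
By \eqref{diag} with hats, Lemma \ref{replace}(b) and the Cauchy--Schwarz inequality, we may replace $\hK_\nu^*D\hK'_\nu$ by $A_D$. Lemmas \ref{replace}(c) and \ref{mean}, applied with $A=T^*A_DT$, then give
\begin{equation}\label{step}
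\EE\,\xi\,\tau(w^*w')=\EE\,\xi\,\tau\big((\Lambda w_-)^*\Op(\widetilde A)\Lambda'w'_-\big)+o(1).
\end{equation}
By \eqref{calculus}, the symbol of $\Lambda D\Lambda'$ at $\sigma=0$ is $\int\overline{b^n_\sigma}\,b'^{\,n'}_\sigma\,\d\sigma$. So by \eqref{block}, for $y$ on the energy shell,
\[
\widetilde A(x,y)=\iint\Sigma_{\lambda(x)}(y',y)\,\overline{b^n_\sigma(x,y')}\,b'^{\,n'}_\sigma(x,y')\,\d y'\,\d\sigma .
\]
The operators $\Lambda w_-$ and $\Op(\widetilde A)\Lambda'w'_-$ are chains of lengths $n-1$ and $n'-1$. The last symbol of the second contains the factor $\widetilde A$, evaluated at the end of its flight. Applying the induction hypothesis to \eqref{step} gives $\EE\,\xi\Theta=o(1)$.
\end{proof}

The same argument controls the remainder in \eqref{foldy}.

\begin{lem}\label{incident}
Let $w$ be a sum of chains in each of which $D_n$ is retarded if $n\geq1$. Then $\|\hK^*w\|_2^2\leq|\scrB|\,\|\Lambda w\|_2^2+o(1)$.
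\end{lem}

\begin{proof}
Expand $\sum_\nu\tau(\hK_\nu\hK_\nu^*ww^*)$ as above, with $\hK_\nu\hK_\nu^*$ as the distinguished factor. If there is an insertion in $w$ or in $w^*$, then Lemma \ref{return} applies to the gap between the distinguished factor and the nearest insertion on that side. The terms with no insertion are bounded by Lemma \ref{replace}(a) and \eqref{dominate}.
\end{proof}

\section{Extracting the Linear Boltzmann Equation}\label{sec:LBE}

\begin{proof}[Proof of Proposition \ref{lower}]
Put
\[
w_m=\varphi(-Z\varphi)^m\Lambda F,\qquad Y^{\delta,m}=\sum_{n=0}^mF'^*\Lambda w_n .
\]
Substituting $Z=X+S$ writes $w_m$ as a signed sum of $2^m$ chains. They are built from the retarded flights $D^{(k)}=\varphi(-S\varphi)^k$. By \eqref{calculus}, on the energy shell $\Lambda D^{(k)}\Lambda$ has the symbol
\[
b^{(k)}_\sigma(x,y)=\i(-\i)^k\int_{\sigma_0+\dots+\sigma_k=\sigma}\prod_{i=0}^k\kappa_\delta(\sigma_i)\prod_{i=1}^k\widetilde T\big(x+(\sigma_0+\dots+\sigma_{i-1})y,\,y\big).
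\]
Let $C_1$ bound $|\widetilde T|$ and $\Sigma^\tot$ on the shells $E\in I$. For $\sigma>0$ we have
\begin{gather}
|b^{(k)}_\sigma|\leq\e^{-s\sigma/2}\frac{(C_1\sigma)^k}{k!},\label{bk1}\\
\lim_{\delta\to0}b^{(k)}_\sigma=\frac{\i\e^{-s\sigma/2}}{k!}\Big(-\i\int_0^\sigma\widetilde T(x+\sigma'y,y)\,\d\sigma'\Big)^k .\label{bk2}
\end{gather}
The majorant in \eqref{bk1} has $L^2(\d\sigma)$-norm at most $s^{-1/2}(2C_1/s)^k$.

Take $s_0=16C_1+1$. In the limit given by Proposition \ref{ladder}, each factor $X$ or $S$ then contributes at most $\frac14$ to the norm of a chain. Together with Lemma \ref{incident} this gives
\begin{equation}\label{geometric}
\|\Lambda w_m\|_2+\|\hK^*w_m\|_2\leq C2^{-m}+o(1),
\end{equation}
with $C$ independent of $\delta$ and $m$. In particular $\|Y^{\delta,m}\|_2\leq C+o(1)$.

Proposition \ref{ladder} also shows that
\begin{equation}\label{mixed}
\EE\,\big|\tau\big((Y^{\delta',m'})^*Y^{\delta,m}\big)-\scrJ^{\delta',m';\delta,m}(E)\big|=o(1),
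\end{equation}
where $\scrJ^{\delta',m';\delta,m}$ is a finite sum of integrals against the measures $\fm_n$. Let $\delta,\delta'\to0$ and $m,m'\to\infty$. For each flight, the sum of \eqref{bk2} over $k$ is an exponential. By \eqref{optical} its squared modulus is $\exp(-s\sigma-\int_0^\sigma\Sigma^\tot)$. So by \eqref{bk1} and dominated convergence, $\scrJ^{\delta',m';\delta,m}$ tends to the function $\scrJ$ of \eqref{J}, boundedly on $I$.

It remains to compare $Y^{\delta,m}$ with $Y$. Let $R=Y-Y^{\delta,m}$, and let $\Pi_\eta$ be the spectral projection of $|R|$ onto $(\eta,\infty)$. We claim that for every $\eta>0$
\begin{equation}\label{measure}
\EE\,\tau(\Pi_\eta)\leq\eta+o(1)
\end{equation}
if $m$ is large and $\delta$ is small in terms of $m$.

To see this, make three substitutions in \eqref{foldy}. First replace $\bT_\eps$ by $\bT$. Then replace $\Gamma$, $u$, $u'$ and $\eps F'^*G_0F$ by their approximations from Lemma \ref{cutoff}. Finally replace $K$ by $\hK$. By H\"older's inequality, Lemma \ref{cutoff} and \eqref{trunc}, each error is a finite sum of terms which tend to zero in some $\|\cdot\|_p$, $p>0$, when $\eps$, $\ell$ and $\delta$ tend to zero in this order. What is left is $Y^{\delta,m}-u''\bV\hK^*w_m$. By Lemma \ref{expansion} and \eqref{geometric}, the last term is at most $C2^{-m}+o(1)$ in $\|\cdot\|_1$. Now \eqref{measure} follows from Chebyshev's inequality and Ky Fan's inequality for the singular values of a sum.

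Fix $\delta',m'$ and put $Y'=Y^{\delta',m'}$. This is a sum of words, each of which is the product of the localised flight $F'^*\Lambda'$ and another word. So $\|Y'\|_1$ and $\|Y'\|_4$ are bounded. Splitting $R=R(1-\Pi_\eta)+R\Pi_\eta$, we get from \eqref{measure}
\[
\|Y'^*R\|_1\leq\eta\,\|Y'\|_1+\eta^{1/4}\|Y'\|_4\|R\|_2+o(1),
\]
and $\|R\|_2\leq C+o(1)$ uniformly in $\delta$ and $m$. Moreover
\[
\tau(|Y|^2)\geq2\Re\tau(Y'^*Y^{\delta,m})+2\Re\tau(Y'^*R)-\tau(|Y'|^2).
\]
We insert \eqref{mixed} and let $\eps\to0$ and $\ell\to0$. We then let $\delta\to0$, $m\to\infty$ and $\eta\to0$. Last of all we let $\delta'\to0$ and $m'\to\infty$. The right-hand side tends to $2\scrJ-\scrJ=\scrJ$ in mean, which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\scrA_r(t;a,b)=\Tr(\rho_{r^{1-d}t}\Op_r(b))$. Let $\scrL_r(a,b)$ be its Laplace transform at $s$, and let $\scrL(a,b)$ be that of $\int f(t)b$. Both $\scrA_r$ and $\int f(t)b$ are bounded by $\|a\|_{L^2}\|b\|_{L^2}$. We may therefore assume that $a$ and $b$ are real and lie in $C_c^\infty(\RR^d\times(\RR^d\setminus\{0\}))$.

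To leading order $FF^*=\Op(\alpha^2)$ and $F'F'^*=\Op(\beta^2)$. So \eqref{planch} and Proposition \ref{lower} show that for $s\geq s_0$
\begin{equation}\label{liminf}
\EE\big(\scrL(\alpha^2,\beta^2)-\scrL_r(\alpha^2,\beta^2)\big)_+\to0 .
\end{equation}
For the opposite bound take $c>\sup|\beta|$ and $\gamma=g\sqrt{c^2-\beta^2}$, where $g\in C_c^\infty(\RR^d\times(\RR^d\setminus\{0\}))$ has values in $[0,1]$. The sharp G\aa rding inequality gives $\Op(\beta^2+\gamma^2)\leq c^2+O(\eps)$. By unitarity,
\[
\scrL_r(\alpha^2,\beta^2)+\scrL_r(\alpha^2,\gamma^2)\leq c^2s^{-1}\int\alpha^2+O(\eps).
\]
Equation \eqref{LBE} conserves mass, so $\scrL(\alpha^2,\beta^2)+\scrL(\alpha^2,\gamma^2)\to c^2s^{-1}\int\alpha^2$ as $g\uparrow1$. Applying \eqref{liminf} with $\gamma$ in place of $\beta$, we conclude that $\scrL_r(\alpha^2,\beta^2)\to\scrL(\alpha^2,\beta^2)$ in probability.

If $g=1$ on $\supp a$, then $4a=(g+a)^2-(g-a)^2$, and likewise for $b$. Hence $\scrL_r(a,b)\to\scrL(a,b)$ and $\scrL_r(a,a)\to\scrL(a,a)$ in probability, for all large $s$.

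Any sequence $r\to0$ has a subsequence along which these limits hold almost surely for all large rational $s$. Along it, $\scrA_r(\cdot;a,b)$ and $\scrA_r(\cdot;a,a)$ converge weak-$*$ in $L^\infty(0,\infty)$ to their Boltzmann counterparts. Now $\scrA_r(\cdot;a,a)$ is the Fourier transform of a positive measure of mass $\|a\|_{L^2}^2$, and its limit is continuous at $t=0$ with this value. As in L\'evy's continuity theorem, these measures are tight. Consequently
\[
\|\rho_{r^{1-d}t}-\rho_0\|_\HS^2=2\|a\|_{L^2}^2-2\scrA_r(t;a,a)
\]
tends to zero with $t$, uniformly along the subsequence. By unitarity the functions $\scrA_r(\cdot;a,b)$ are equicontinuous, so they converge locally uniformly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stationary}]
The ergodic theorem gives (H1). For (H2), tile $\RR^d$ by cubes $A$ of a fixed side $\eta$, and let $A^*$ be the concentric cube of side $3\eta$. For small $r$, the expectation in (H2) is at most $\sum_A\EE\,\mu_r(A^*)^2$. The sum runs over the $O(\eta^{-d}r^{-d(d-1)})$ cubes that meet $r^{1-d}\scrK$.

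Fix $\rho$, and let $\scrT_\rho$ be generated by the points at distance more than $\rho$ from the centre of $A$. For small $r$ it contains the $\sigma$-algebra on which we condition in (H2). By Jensen's inequality,
\[
\EE\,\mu_r(A^*)^2\leq\EE\big(\EE[\#(\scrP\cap A^*)\mid\scrT_\rho]^2\big).
\]
By stationarity the right-hand side does not depend on $A$. By the reverse martingale theorem it tends to $\EE\,\mu_\infty(A^*)^2$ as $\rho\to\infty$, where $\mu_\infty$ is the conditional intensity given $\scrT$.

The measure $\mu_\infty$ is stationary, so the upper limit of the expression in (H2) is at most
\[
C\eta^{-d}\,\EE\,\mu_\infty(A^*)^2\leq C\,\EE\int_{[0,1]^d}\mu_\infty\{q':|q-q'|\leq C\eta\}\,\d\mu_\infty(q).
\]
The hard core makes $\mu_\infty$ locally bounded, and by assumption it has no atoms. Hence this tends to zero with $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mosaic}]
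The sets $\scrP_r$ are $c_\scrP/3$-separated and satisfy (H1). For small $r$, every block that can reach $r^{1-d}\scrK$ stays inside $r^{1-d}\scrQ$, whatever its shift. Its shift is therefore independent of the scatterers on which we condition in (H2), and $\mu_r$ is the unconditional intensity. A ball of radius $Rr$ can be reached by only $O(1)$ points of $\scrP$, so its $\mu_r$-mass is $O((Rr/\eta_r)^d)$. This tends to zero, and (H2) follows.
\end{proof}

\end{document}
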